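\documentclass[envcountsame]{llncs}
\usepackage{amsmath,amssymb}

\newcommand{\crg}{\mathrm{cr}}
\newcommand{\crs}{\mathrm{cr}^{*}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cart}{\mathbin{\square}}

\begin{document}

\title{Exact Crossing Number of Toroidal Grids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We prove that the Cartesian product of cycles $C_m\cart C_n$ has crossing
number exactly $(m-2)n$ for all $n\geq m\geq3$. This was conjectured by
Harary, Kainen and Schwenk in 1973, and has been known for $m\leq7$ and for
$n\geq m(m+1)$. The proof is elementary and uses none of the known cases.
Its main tool is a weighted inequality by which pairwise disjoint cycles in
one direction of the grid force quadratically many crossings among the
cycles in the other direction.
\end{abstract}

\section{Introduction}

The crossing number $\crg(G)$ is the least number of edge crossings with
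which a graph $G$ can be drawn in the plane. Its exact value is known for
remarkably few families of graphs. When Hlin\v en\'y and Sankaran~\cite{HS}
showed how to compute it for simple graphs of bounded vertex cover, they
illustrated this shortage by three classical families for which only a
conjectured formula was available: complete graphs, complete bipartite
graphs, and toroidal grids. Proofs of the first two formulas were announced
by OpenAI in 2026~\cite{OAI1,OAI2}, see also~\cite{Balko}. This paper deals
with the third one.

The {\em toroidal grid} $C_m\cart C_n$ is the Cartesian product of cycles of
lengths $m$ and~$n$. Harary, Kainen and Schwenk~\cite{HKS} conjectured that
its crossing number is $(m-2)n$ whenever $n\geq m\geq3$. This was confirmed
one value at a time, for $m=3$~\cite{RB}, $m=4$~\cite{BR,DR},
$m=5$~\cite{RT,KRS}, $m=6$~\cite{ARR6,RS} and $m=7$~\cite{ARR7,AR}. Glebsky
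and Salazar~\cite{GS} proved the conjecture for all $n\geq m(m+1)$.

For unrestricted $m$ and $n$, Ju\'arez and Salazar~\cite{JS} obtained half
of the conjectured value, and the full value for drawings in which the $n$
copies of $C_m$ are pairwise disjoint. Salazar and Ugalde~\cite{SU} gave the
lower bound $(0.8-\eps)mn$ for large~$m$. In the case $m=n$, the work of
Pach, Rubin and Tardos on touching curves~\cite{PRT} yields the conjectured
leading term. To our knowledge, the exact value has remained open for all
$m\geq8$ and $m\leq n<m(m+1)$. We prove the conjecture in full.

\begin{theorem}\label{thm:main}
For all integers $n\geq m\geq3$ we have $\crg(C_m\cart C_n)=(m-2)n$.
\end{theorem}

Several ingredients of the proof are classical. The view of the grid as two
families of closed curves, the induction by deleting a heavily crossed
cycle, and the counting of crossings around the middle one of three disjoint
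cycles all appear in the papers above, notably in \cite{RB,RT,JS}. Our local
estimate is Zarankiewicz's bound for $K_{3,a}$~\cite{Zar}, and the same
quadratic function counts the crossings inside clusters in~\cite{CRS,HS}.
We select disjoint cycles greedily, as in the usual proof of the Caro--Wei
bound on the independence number~\cite{Wei}. What we add is
Lemma~\ref{lem:weighted}, which sums the local quadratic estimates without
any loss, and the observation that this sum pays exactly for the cycles
which were not selected.

\section{Basic Definitions}\label{sec:prelim}

In a {\em drawing} of a graph, the vertices are distinct points of the plane
and the edges are polygonal curves which avoid all vertices except their own
ends. Apart from common ends, the curves have finitely many intersections,
and each is a transversal double point, called a {\em crossing}. We permit
crossings of adjacent edges and self-crossings of edges, so that suppressing
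a vertex of degree two turns a drawing into a drawing. This does not affect
the minimum~$\crg(G)$.

The vertices of $C_m\cart C_n$ are $v_{i,j}$ for $i\in\mathbb Z_n$ and
$j\in\mathbb Z_m$. Its edges are partitioned into $n$ {\em red cycles}
$R_i=v_{i,0}v_{i,1}\dots v_{i,m-1}$ and $m$ {\em blue cycles}
$B_j=v_{0,j}v_{1,j}\dots v_{n-1,j}$. The word {\em cycle} will always refer
to one of these. In a drawing we identify each cycle with its closed curve,
which may cross itself, and we often identify $R_i$ with its index~$i$. Two
cycles of the same colour cross an even number of times, and they are
{\em disjoint} if this number is zero.

\begin{definition}\label{def:counts}
For a drawing $D$ of $C_m\cart C_n$, let $\crs(D)$ be the number of crossings
between edges of distinct cycles. Furthermore, let
\begin{itemize}
\item $c_{ij}$ be the number of crossings of $R_i$ with $B_j$
(the vertex $v_{i,j}$ is not a crossing),
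\item $c_i=\sum_jc_{ij}$ and $y_i=m-1-c_i$,
\item $k_i$ be the number of crossings of $R_i$ with the other red cycles, and
\item $X$ be the number of crossings between distinct blue cycles.
\end{itemize}
Thus $\crs(D)=X+\sum_i(c_i+k_i/2)$.
\end{definition}

Besides the parity of crossings of closed curves, we need only one
topological fact.

\begin{theorem}[Hanani \cite{Han}, Tutte \cite{Tut}]\label{thm:HT}
In every drawing of $K_{3,3}$, some two edges without a common end cross an
odd number of times.
\end{theorem}

Put $Z(a)=\lfloor\frac a2\rfloor\lfloor\frac{a-1}2\rfloor
=\lfloor(a-1)^2/4\rfloor$. For a real number $\mu$ with fractional part
$\{\mu\}$, put $\rho(\mu)=\{\mu\}(1-\{\mu\})$. Every integer $a\geq0$
satisfies
\begin{equation}\label{eq:tangent}
Z(a)\;\geq\;\mu(a-1-\mu)-\rho(\mu).
\end{equation}
Indeed, this is clear for integer $\mu$, and the right-hand side is linear
in $\mu$ between consecutive integers.

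\section{Crossings Forced by Disjoint Cycles}\label{sec:forced}

Let us first outline the argument. To prove $\crs(D)\geq(m-2)n$, we must find
$m-2-c_i-k_i/2$ blue--blue crossings for each red cycle~$R_i$. We think of
this number as the demand of~$R_i$. It equals $y_i-\lambda_i$, where
$\lambda_i=1+k_i/2$. Select a red cycle $R_i$ of the largest demand, discard
all red cycles crossing it, and repeat. One such step disposes of at most
$\lambda_i$ cycles, of total demand at most
$\lambda_i(y_i-\lambda_i)\leq Z(m-c_i)$. On the other hand, at least $m-c_i$
blue cycles do not cross $R_i$, and we expect them to make $Z(m-c_i)$
crossings as they pass~$R_i$.

The obstacle is that a blue cycle may avoid these crossings by running
through another selected red cycle. We control this loss in the present
section. Throughout it, we consider a drawing in which
\begin{equation}\label{eq:light}
c_i\leq m-1\quad\mbox{for all }i\in\mathbb Z_n.
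\end{equation}

\begin{lemma}\label{lem:face}
All red cycles disjoint from $R_h$ lie in one face of~$R_h$. In particular,
a blue path which avoids the vertices of $R_h$, and has both ends on red
cycles disjoint from $R_h$, crosses $R_h$ an even number of times.
\end{lemma}

\begin{proof}
By \eqref{eq:light}, some $B_j$ does not cross~$R_h$. The curve $B_j$ without
the point $v_{h,j}$ lies in one face of $R_h$, and it contains a vertex of
every other red cycle.
\qed\end{proof}

\begin{definition}\label{def:window}
A {\em window} is a triple $(g,i,h)$ of distinct indices, appearing in this
cyclic order in $\mathbb Z_n$, such that either
\begin{itemize}
\item[(1)] $R_g,R_i,R_h$ are pairwise disjoint, or
\item[(2)] $R_i$ crosses one of $R_g,R_h$ exactly twice, and the other two
pairs are disjoint.
\end{itemize}
We call $g$ and $h$ the {\em ends} of the window. The {\em in-arc} of $B_j$ is
the path $v_{g,j}v_{g+1,j}\dots v_{i,j}$, and its {\em out-arc} is the path
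$v_{i,j}v_{i+1,j}\dots v_{h,j}$. The cycle $B_j$ is {\em clean} for the window
if its in-arc crosses neither $R_i$ nor $R_h$, its out-arc crosses neither
$R_i$ nor $R_g$, and in case (2) also $c_{ij}=0$.
\end{definition}

\begin{lemma}\label{lem:window}
If $a$ blue cycles are clean for a window, then there are at least $Z(a)$
crossings between the in-arc of one blue cycle and the out-arc of another.
\end{lemma}

\begin{proof}
Let $B_j$ be clean for $(g,i,h)$. Its two edges at $v_{i,j}$ start in the
same face of~$R_i$. This follows from Lemma~\ref{lem:face} in case (1), and
from $c_{ij}=0$ in case (2). The faces on the two sides of a closed curve are
distinct, so both edges leave $v_{i,j}$ on the same side of~$R_i$. We can
therefore pull $B_j$ slightly off $R_i$. Its two arcs then meet in a new
point $x_j$, which we join to $v_{i,j}$ by a short uncrossed segment.

The cycles $R_g,R_i,R_h$ have spanning paths $P_g,P_i,P_h$ which do not cross
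one another. In case (2) we get them by deleting from $R_i$ the edge with the
first of the two crossings, and from the other cycle the edge with the second
one. Fix a vertex on each of the three paths. Join every $x_j$ to these three
vertices, following the in-arc and $P_g$, the short segment and $P_i$, and
the out-arc and $P_h$, respectively.

For any three clean cycles this gives, after a small perturbation, a drawing
of $K_{3,3}$. Two of its edges without a common end can cross only where an
in-arc crosses the out-arc of a different cycle. Consider the graph on the
$a$ clean cycles in which two of them are adjacent if they have no such
crossing. It is triangle-free by Theorem~\ref{thm:HT}. By Mantel's theorem it
has at least $\binom a2-\lfloor a^2/4\rfloor=Z(a)$ non-adjacent pairs.
\qed\end{proof}

\begin{definition}\label{def:mate}
Let $I$ be a nonempty set of pairwise disjoint red cycles. Positive real
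weights $(\mu_i)_{i\in I}$ are {\em balanced} if none of them exceeds one
third of their sum. A red cycle $q\notin I$ is a {\em mate} of $i\in I$ if
$R_q$ crosses $R_i$ exactly twice and is disjoint from the other members
of~$I$. The {\em neighbours} of $q$ are the two members of $I$ next to $q$ in
the cyclic order of~$\mathbb Z_n$.
\end{definition}

The following lemma is the core of the paper.

\begin{lemma}\label{lem:weighted}
Let $I$ be a set of pairwise disjoint red cycles with balanced
weights~$\mu_i$. Then
\begin{equation}\label{eq:weighted}
X\;\geq\;\sum_{i\in I}\big(\mu_i(y_i-\mu_i)-\rho(\mu_i)\big).
\end{equation}
Moreover, let $q$ be a mate of $i_0\in I$, and let $\nu>0$ be at most the
weight of each neighbour of~$q$. Then $\nu(y_q-c_{i_0}-\nu)-\rho(\nu)$ may be
added to the right-hand side of~\eqref{eq:weighted}.
\end{lemma}

\begin{proof}
Let the weights sum to~$3w$. Fix a linear order $\prec$ of $I$ in which the
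weights do not increase. The members of $I$ cut the cyclic order of
$\mathbb Z_n$ into $|I|$ {\em gaps}, and every blue edge belongs to one gap.

\smallskip\noindent{\em Choosing the windows.}
Partition a circle of length $3w$ into half-open intervals of lengths
$\mu_i$, in the cyclic order of~$I$. Choose a point $\theta$ of the circle
uniformly at random. The members whose intervals contain $\theta$, $\theta+w$
and $\theta+2w$ are the {\em roots}. They are distinct since the weights are
balanced, and they cut the cyclic order into three {\em sectors}.

We assign a window $(g,i,h)$ to every $i\in I$. If $i$ is a root, the ends
are the other two roots. Otherwise they are the nearest members, one on each
side of $i$, which are roots or precede $i$ in~$\prec$. In the latter case
the window lies within one sector.

No crossing is counted by Lemma~\ref{lem:window} for two different windows.
Indeed, suppose that a crossing between the gaps $p\neq p'$ is counted for
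the window of~$i$. If $p,p'$ lie in different sectors, then $i$ is the root
shared by these sectors. Otherwise $i$ is the $\prec$-first member between
$p$ and $p'$ within their sector. Hence $X\geq\sum_{i\in I}Z(a_i)$, where
$a_i$ is the number of blue cycles clean for the window of~$i$. In view
of~\eqref{eq:tangent}, inequality \eqref{eq:weighted} will follow from
\begin{equation}\label{eq:expect}
\mathbb E\sum_{i\in I}\mu_i(m-a_i)\;\leq\;\sum_{h\in I}\mu_hc_h .
\end{equation}

\smallskip\noindent{\em Charging the losses.}
For $h\in I$, a blue cycle $B_j$ and a gap $p$, the crossings of $R_h$ with
the edges of $B_j$ in $p$ form a {\em group}. A nonempty group {\em spoils}
the window of $i$ in two situations:
\begin{itemize}
\item $i=h$, and $p$ lies in the window, or
\item $h$ is an end of the window, and $p$ lies between $i$ and the other end.
\end{itemize}
The cycle $B_j$ is clean for a window unless one of its groups spoils it. Let
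the {\em cost} of a group be the total weight of the members whose windows it
spoils. For \eqref{eq:expect} it suffices to show that the expected cost of a
nonempty group is at most $\mu_h$ times its size.

If the gap $p$ is incident with $h$, then only the window of $h$ is spoiled,
and the cost is~$\mu_h$. Otherwise the group has at least two crossings by
Lemma~\ref{lem:face}, and we show that its expected cost is at most~$2\mu_h$.
Cutting the cyclic order at $h$ and $p$ splits $I\setminus\{h\}$ into two
nonempty {\em sides} $L$ and~$L'$. Call a side {\em late} if $h$ precedes all
of its members in~$\prec$.

Suppose that both sides contain a root. If $h$ is not a root, nothing is
spoiled, because $p$ is outside the sector of~$h$. If $h$ is a root, only the
windows of the other two roots are spoiled.

Suppose now that one side, say $L$, contains no root. Then $L'$ contains at
least two roots, so it does not fit strictly inside a window, and no window
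of a member of $L'$ is spoiled. A spoiled window of $h$, or of a member of
$L$, has all of $L$ strictly inside. So only the windows of $h$ and of the
$\prec$-first member of $L$ can be spoiled. Either of these requires that $h$
is a root or that $L$ is late.

Consequently, the cost is at most $2\mu_h$ if both sides are late, or if some
late side contains no root. In all other cases the cost is at most $2w$, and
it is zero unless $h$ is a root. The latter event has probability
$\alpha=\mu_h/w$. So if no side is late, the expected cost is at most
$2w\alpha=2\mu_h$.

It remains to consider exactly one late side~$L$. Let $\beta$ be the
probability that $L$ contains a root. The intervals of $h$ and of $L$ are
adjacent on the circle. Reducing them modulo $w$, we see that both contain
one of the three chosen points with probability
$\max\{0,\alpha+\beta-1\}\leq\alpha\beta$. The expected cost is thus at most
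$2\mu_h(1-\beta)+2w\alpha\beta=2\mu_h$. This proves~\eqref{eq:expect}.

\smallskip\noindent{\em Adding the mate.}
Give $q$ the window whose ends are its two neighbours, and let $a_q$ be the
number of its clean cycles. The crossings counted for this window have both
edges in one gap, so they were not counted before.

At most $c_q+c_{i_0}$ blue cycles cross $R_q$ or~$R_{i_0}$. Suppose that
another cycle $B_j$ is not clean. Then, for a neighbour $h\neq i_0$ of $q$,
the cycle $R_h$ crosses the arc of $B_j$ between $q$ and the other neighbour.
It does so at least twice by Lemma~\ref{lem:face}. These crossings lie in a
gap incident with $h$, so their group has so far cost only~$\mu_h$, and it
can bear the additional cost $\nu\leq\mu_h$. Therefore \eqref{eq:expect}
remains true with $\nu(m-a_q)$ added on the left and $\nu(c_q+c_{i_0})$ added
on the right. We conclude by \eqref{eq:tangent} again.
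\qed\end{proof}

\section{Counting the Crossings in a Minimal Counterexample}\label{sec:counting}

Put $F(m,n)=mn-2\max\{m,n\}$. Suppose that some drawing $D$ of some
$C_m\cart C_n$, $n\geq m\geq3$, has
$$\crs(D)=F(m,n)-\Delta\qquad\mbox{with }\Delta\geq1,$$
and choose it with $m+n$ minimum. The rest of this section derives a
contradiction. For every red cycle we define the integers
$$\lambda_i=1+k_i/2,\qquad \delta_i=y_i-\lambda_i,\qquad
\eps_i=\lambda_i-\delta_i=c_i+k_i-(m-3).$$
Here $\delta_i$ is the demand from Section~\ref{sec:forced}, and
Definition~\ref{def:counts} gives
\begin{equation}\label{eq:demand}
X=\sum_i\delta_i-\Delta .
\end{equation}
We will freely use the identities
$y_i=\lambda_i+\delta_i=2\lambda_i-\eps_i=2\delta_i+\eps_i$.

Deleting the edges of some cycles, and suppressing or removing the affected
vertices, leaves a drawing of a smaller grid $C_{m'}\cart C_{n'}$. So at least
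$F(m',n')$ of the counted crossings remain. This also holds if
$\min\{m',n'\}\leq2$, since then $F(m',n')\leq0$.

In particular, a blue cycle carries at most $n-\Delta$ counted crossings. A
red cycle carries at most $m-\Delta$ of them if $n=m$, and at most
$m-2-\Delta$ if $n>m$. Hence \eqref{eq:light} holds, and
\begin{equation}\label{eq:single}
\eps_i\leq3-\Delta\quad\mbox{if }n=m,\qquad\qquad
\eps_i\leq0\quad\mbox{if }n>m.
\end{equation}
Every counted crossing lies on two cycles, and so
\begin{equation}\label{eq:sum1}
\sum_i\eps_i\;\geq\;2\crs(D)-m(n-\Delta)-n(m-3)\;=\;(m-2)\Delta-n\;\geq\;m-n-2.
\end{equation}

If $n=m$, we define $\bar\eps_j$ for $B_j$ in the same way as $\eps_i$
for~$R_i$. Deleting both $R_i$ and $B_j$ removes
$\eps_i+\bar\eps_j+2(m-3)-c_{ij}$ counted crossings, which is at most
$2m-3-\Delta$. Together with double counting, this gives
\begin{equation}\label{eq:pair}
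\eps_i+\bar\eps_j\leq3-\Delta+c_{ij},\qquad\qquad
\sum_i\eps_i+\sum_j\bar\eps_j=2m-2\Delta .
\end{equation}
Summing the first relation over $j$ and using the second, we get for $n=m$
and every red cycle $R_i$ that
\begin{equation}\label{eq:sum2}
\sum_h\eps_h\;\geq\;m\eps_i-c_i-2 .
\end{equation}

\begin{lemma}\label{lem:colour}
After possibly exchanging the colours in the case $n=m$, the following hold.
\begin{itemize}
\item[(a)] Every red cycle has $\eps_i\leq2$, and $\eps_i\leq1$ unless $k_i=0$.
\item[(b)] Every red cycle has $\lambda_i\leq m/2$, and no two disjoint red
cycles both attain this bound.
\end{itemize}
\end{lemma}

\begin{proof}
Note that $2\lambda_i\leq m-1+\eps_i$. So for $n>m$ both claims follow
from~\eqref{eq:single}, and in general (a) implies the first part of~(b).

Let $n=m$. By \eqref{eq:pair} we can name the colours so that
$\sum_j\bar\eps_j\geq m-\Delta$. If $\eps_i=2$, then $\Delta=1$ and
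$\bar\eps_j\leq c_{ij}$ for all~$j$. Hence $c_i\geq m-1$ and $k_i=0$, which
proves~(a).

Suppose that two disjoint red cycles have $\lambda_i=m/2$. Then $m\geq4$, and
each of them has $k_i=m-2$, so $c_i=0$ and $\eps_i=1$ by~(a). Now
\eqref{eq:pair} gives $\bar\eps_j\leq1$ for all $j$, and so the blue cycles
satisfy~(a). They satisfy (b) as well. Otherwise we could delete two red and
two blue cycles together with at least $4(m-2)$ crossings, leaving fewer than
$(m-2)(m-4)=F(m-2,m-2)$. It remains to exchange the colours.
\qed\end{proof}

\subsection{A Greedy Family of Red Cycles}

Sort the red cycles by nonincreasing $\delta_i$, breaking ties by
nondecreasing~$\lambda_i$. Going through them in this order, put a cycle into
$I$ if it is disjoint from all cycles already in~$I$. Let
$S=\sum_{i\in I}\lambda_i$.

The members of $I$ have $2(S-|I|)$ crossings with the $n-|I|$ other red
cycles, and each of these has at least two of them. Hence $S\geq n$, and at
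most $S-n$ red cycles outside $I$ fail to be mates. By
Lemma~\ref{lem:colour}(b) we also get $|I|\geq3$.

A member $i\in I$ is crossed by $d_i\leq\lambda_i-1$ red cycles. Let $M_i$
consist of the mates of $i$ together with $\lambda_i-1-d_i$ formal
{\em dummies}. A dummy $q$ has, by definition, $\delta_q=0$ and
$\lambda_q=y_q=\eps_q=1$. There are no dummies if $S=n$. In general,
\begin{equation}\label{eq:mates}
\lambda_i-1\;\geq\;|M_i|\;\geq\;\lambda_i-1-(S-n)\;\geq\;\lambda_i-1-(S-m).
\end{equation}

If $\lambda_i\geq2$, then $\delta_i\geq1$ by Lemma~\ref{lem:colour}(a). A
mate of $i$ comes after $i$ in the sorted order. Therefore
\begin{equation}\label{eq:tie}
\mbox{every $q\in M_i$ has $\delta_q\leq\delta_i$, and if
$\delta_q=\delta_i$, then $y_q\geq y_i$.}
\end{equation}
Put $\sigma_i=\sum_{q\in M_i}(\delta_i-\delta_q)\geq0$. Assign every red cycle
outside $I$ to an earlier member of $I$ crossing it. The member $i$, the
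cycles assigned to it, and its dummies are at most $\lambda_i$ objects, each
of demand at most~$\delta_i$. So their total demand is at most
$\lambda_i\delta_i-\sigma_i$, and \eqref{eq:demand} yields
\begin{equation}\label{eq:upper}
X\;\leq\;\sum_{i\in I}(\lambda_i\delta_i-\sigma_i)-1 .
\end{equation}

We compare this with Lemma~\ref{lem:weighted} for weights
$\mu_g=\lambda_g+f_g$. Since
$\mu_g(y_g-\mu_g)=\lambda_g\delta_g-f_g(f_g+\eps_g)$, we call
$P=\sum_{g\in I}f_g(f_g+\eps_g)$ the {\em price} of these weights.

\begin{corollary}\label{cor:key}
Let $(\mu_g)_{g\in I}$ be balanced weights of price~$P$. If they are integers,
then $P\geq1$. Furthermore, let $i\in I$, $q\in M_i$ and $\nu>0$, where $\nu$
is at most the weight of each neighbour of $q$ unless $q$ is a dummy. Then
\begin{equation}\label{eq:key}
\sum_{g\in I}\sigma_g+\nu(y_q-c_i-\nu)-P\;\leq\;r-1,
\qquad\mbox{where }r=\rho(\nu)+\sum_{g\in I}\rho(\mu_g).
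\end{equation}
\end{corollary}

\begin{proof}
Combine \eqref{eq:upper} with Lemma~\ref{lem:weighted}. For a dummy $q$ we
use \eqref{eq:weighted} alone, because
$\nu(1-c_i-\nu)-\rho(\nu)\leq Z(2)=0$ by~\eqref{eq:tangent}.
\qed\end{proof}

The weights $\mu_i=\lambda_i$ have price zero, so they are not balanced. In
other words, $I$ has a {\em heavy} member, one with $\lambda_i>S/3$. There
are at most two heavy members, and they satisfy $\lambda_i\geq2$ and
$\eps_i\leq1$. (At this point we already know that $n<3m/2$.)

\subsection{Paying for the Heavy Cycles}

To finish, we rebalance the weights and recover the price from one mate.
Write $S=3N+s$ with $s\in\{0,1,2\}$, and let $e$ be the sum of $\lambda_i-N$
over the heavy members. We first exclude the smallest values of~$e$.

\begin{lemma}\label{lem:small}
We have $e\geq3$, or $e=2$ and $s=0$.
\end{lemma}

\begin{proof}
Suppose instead that $e\leq\min\{2,s+1\}$. Start with the weights $\lambda_g$
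and lower the heavy ones to~$N$. If $e\leq s$, the weights are now balanced.
If $e=s+1$, they sum to $3N-1$. As $|I|\geq3$, one of them is then smaller
than $N$ (so $N\geq2$), and we raise it by one, at a price of at most~$3$.

Let $i$ be a heavy member with the largest $y_i$, and put $b=y_i-2N$. Then
$b\geq2(\lambda_i-N)-1\geq1$. Lowering a heavy weight by $t$ to the value $N$
has price at most $t(b-t)$. Thus the total price is bounded as follows.
$$
\begin{array}{c|c|c|c|c}
(e,s)~&~(1,0)~&~(1,1)\mbox{ or }(1,2)~&~(2,1)~&~(2,2)~\\\hline
P\leq~&b+2&b-1&~2b+1~&2b-2
\end{array}
$$
By \eqref{eq:mates} and $m\geq y_i+1$, we have
$|M_i|\geq(\lambda_i-N)+b-s$. If $M_i$ is empty, this forces $b=1$ and $s=2$.
Then $P\leq0$, contrary to Corollary~\ref{cor:key}.

So $M_i\neq\emptyset$. If some $q\in M_i$ has $y_q\geq y_i$, then
$y_q-c_i-1\geq2y_i-m\geq2y_i-S$. Otherwise, by \eqref{eq:tie}, any $q\in M_i$
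satisfies $\sigma_i\geq\delta_i-\delta_q+|M_i|-1$, and \eqref{eq:mates} gives
$$\sigma_i+y_q-c_i-1\;\geq\;2y_i-S+\lambda_q-2 .$$
Here $\lambda_q\geq2$ unless $q$ is a dummy, and $2y_i-S=N+2b-s$. In both
cases, \eqref{eq:key} with $\nu=1$ and $r=0$ implies
$$P\;\geq\;N+2b-s,$$
with strict inequality if there are no dummies.

This contradicts the table, except when $(e,s)=(2,1)$, $N=2$ and equality
holds. In that case $m\leq S=7$, so all $\lambda_g\leq3$ and there are two
heavy members with $\lambda_g=3$. Lemma~\ref{lem:colour}(b) gives $m\geq7$.
Hence $S=n$, there are no dummies, and equality does not hold.
\qed\end{proof}

For larger $e$ we need a mate with large~$y_q$. We use the notation
$$K=S/3,\qquad\omega=S-m\geq0,\qquad E_i=\lambda_i-K,\qquad H=\sum E_i .$$
From now on, sums without a range run over the heavy members. Let $\chi_i=1$
if $\lambda_i=m/2$ and $\chi_i=0$ otherwise, and put $\chi=\sum\chi_i$. We
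record what Lemmas~\ref{lem:colour} and~\ref{lem:small} say about these
numbers.
\begin{itemize}
\item[(H1)] With one heavy member, $H\geq2$ and $K\geq2H$.
\item[(H2)] With two heavy members, $K\geq H+|I|-2$. The difference $d\geq0$
of their values $E_i$ is an integer, and $\sum E_i^2=(H^2+d^2)/2$. Either
$H\geq2$, or $H=5/3$ and $d=1$.
\item[(H3)] The largest $E_i$ is at least~$1$. The numbers $3E_i$ are
integers, and $H$ is an integer exactly when $K$ is.
\item[(H4)] We have $\chi\leq1$. If $\chi_i=1$, then $\eps_i=1$ and
$E_i\geq4/3$, and with two heavy members also $d\geq1$.
\end{itemize}

\begin{lemma}\label{lem:goodmate}
Let $i$ be heavy and $0<\tau\leq E_i$. Put $\gamma=0$ if $\eps_i=1$ and at
most one red cycle has $\eps_h=2$, and put $\gamma=2+\omega$ otherwise. Then
some $q\in M_i$ satisfies
$$\sigma_i+\tau(y_q-y_i)\;\geq\;
\min\{0,\;3E_i-\chi_i-\tau(2+\eps_i+\gamma)\}.$$
\end{lemma}

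\begin{proof}
Let $p=|M_i|$. By \eqref{eq:mates},
$$p\;\geq\;\lambda_i-1-\omega\;=\;3E_i+(m-1-2\lambda_i)\;=\;3E_i+c_i-\eps_i .$$
If $E_i\geq1$, this gives $p\geq3E_i-\chi_i$ and $p\geq c_i+2$. If $E_i<1$,
then the other heavy member has a larger value of $\lambda$, so
$\lambda_i\leq m/2-1$. This gives $p\geq3E_i+1\geq2$ and $p\geq c_i$, and
$\tau<1$. In both cases
\begin{equation}\label{eq:p}
p\geq2,\qquad p\geq2\tau,\qquad p-\tau\,\frac{c_i+2}p\;\geq\;3E_i-\chi_i-\tau .
\end{equation}

Next we bound $\Gamma=\sum_{q\in M_i}(1-\eps_q)$, to which the dummies
contribute nothing. Let $J$ consist of $i$ and its mates, and let
$\Gamma'=\sum_{h\in J}(1-\eps_h)=\Gamma+1-\eps_i$. All members of $J$ have
$\eps_h\leq1$. There are three cases, and $n=m$ holds in the first two.
\begin{itemize}
\item Exactly $t\geq1$ red cycles have $\eps_h=2$. Such a cycle has
$c_h=m-1$, so \eqref{eq:sum2} bounds the sum of $1-\eps_h$ over all red
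cycles by~$1$. Hence $\Gamma'\leq t+1\leq m$.
\item The largest value of $\eps_h$ is $1$. Then \eqref{eq:sum2} gives
$\Gamma'\leq c_h+2\leq m$ for every $h$ attaining it.
\item All red cycles have $\eps_h\leq0$. Then all $\lambda_h\leq(m-1)/2$, and
$n\leq S<3(m-1)/2$. By \eqref{eq:sum1}, $\Gamma'\leq|J|+n-m+2\leq m$.
\end{itemize}
So always $\Gamma\leq m-1+\eps_i=2\lambda_i+c_i\leq2p+2\omega+c_i+2$. If
$\gamma=0$, the first two cases give $\Gamma\leq c_i+2$. Either way,
$\Gamma/p\leq\gamma+(c_i+2)/p$.

If some $q\in M_i$ has $y_q\geq y_i$, we are done. Otherwise $\sigma_i\geq p$
by~\eqref{eq:tie}. Since $y=2\delta+\eps$, the average of $y_q-y_i$ over
$M_i$ equals $1-\eps_i-\Gamma/p-2\sigma_i/p$. Choose $q$ attaining at least
the average. As $p\geq2\tau$, we obtain
\begin{align*}
\sigma_i+\tau(y_q-y_i)&\;\geq\;(p-2\tau)\,\sigma_i/p+\tau(1-\eps_i-\Gamma/p)\\
&\;\geq\;p-\tau\,\frac{c_i+2}p-\tau(1+\eps_i+\gamma),
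\end{align*}
and \eqref{eq:p} finishes the proof.
\qed\end{proof}

We can now prove the lower bound, in a form which does not even count the
self-crossings of the cycles.

\begin{theorem}[refinement of Theorem~\ref{thm:main}]\label{thm:strong}
Let $n\geq m\geq3$. Every drawing $D$ of $C_m\cart C_n$ satisfies
$\crs(D)\geq(m-2)n$.
\end{theorem}

The matching drawing is well known~\cite{HKS}. Draw the blue cycles as $m$
concentric circles. Draw each red cycle as a radial path, together with a
closing edge which runs beside the path and crosses the $m-2$ intermediate
circles. Therefore Theorem~\ref{thm:strong} implies Theorem~\ref{thm:main}.

\begin{proof}
We continue with the minimal counterexample. Put $\nu=H/2$ if $|I|\geq4$, and
$\nu=H$ if $|I|=3$. Note that $H\leq K$. For each heavy $i$ let
$\tau_i=\nu E_i/H$, let $q_i\in M_i$ be given by Lemma~\ref{lem:goodmate}
for $\tau=\tau_i$, and put $Q_i=\sigma_i+\tau_i(y_{q_i}-y_i)$.

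We lower the heavy weights from $\lambda_i$ to $K$, at the price
$\sum E_i(E_i-\eps_i)$. Then we raise other weights by $H$ in total, without
exceeding~$K$, so that the result is balanced. The choice of the raised
members may depend on~$q_i$. However, $r$ will not depend on it, and neither
will our upper bound $P'$ on the price of raising.

Average \eqref{eq:key} over the heavy members $i$, with coefficients
$E_i/H$. Using $y_i-c_i=K+4E_i+1-2\eps_i+\omega$, we get $T\leq r-1$, where
$$
T=\sum\Big(Q_i+\tau_i(K+4E_i+1-2\eps_i+\omega)-E_i(E_i-\eps_i)\Big)-\nu^2-P'.
$$
We show that in fact $T>r-1$.

\smallskip\noindent{\em Case $|I|\geq4$.}
At least two members have $\lambda_g\leq K-H/2$. Indeed, with two heavy
members the remaining values $\lambda_g$ sum to $K-H$. With one heavy member
there are at least three remaining values, and they sum to $2K-H$. We raise
two such members by $H/2$ each. Since $H\leq K$, we can include every
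neighbour of $q_i$ whose weight is less than $\nu=H/2$. By
Lemma~\ref{lem:colour}(a) we may take $P'=H^2/2+2H$.

Here $\tau_i=E_i/2$, so Lemma~\ref{lem:goodmate} and (H4) give
$Q_i\geq-E_i\omega/2-\chi_i/3$. Hence
$$T\;\geq\;\frac H2(K-3)+\sum E_i^2-\frac34H^2-\frac\chi3 .$$
With one heavy member, (H1) gives $T\geq H(5H-6)/4-1/3>1$. With two, (H2)
gives
$$T\;\geq\;\frac{H(H-2)}4+\frac{d^2}2-\frac\chi3 .$$
In view of (H4), this is at least $1/36$ for $H=5/3$, at least $0$ for $H=2$,
and at least $7/36$ for $H\geq7/3$.

On the other hand, $r\leq2\rho(K)+3\rho(H/2)$. If $H$ is an integer, then
$r\leq3/4$. Otherwise $r\leq5\cdot\frac29=10/9$, and for $H=5/3$ we have
$r\leq31/36$. In each case $T>r-1$.

\smallskip\noindent{\em Case $|I|=3$.}
We set all three weights to $K$, which is at least $\nu=H$. We may take
$P'=H^2+2H$, and we have $r\leq4\cdot\frac29<1$. So it is enough to show
$T\geq0$. Now $\tau_i=E_i$, and
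$$T=H(K-2-2H)+3\sum E_i^2+\sum Q_i',\qquad
\mbox{where }Q_i'=Q_i+E_i(1-\eps_i+\omega).$$
Lemma~\ref{lem:goodmate} gives $Q_i'\geq\min\{0,-\chi_i-2E_i\eps_i\}$. With
one heavy member, (H1) then yields $T\geq H(3H-4)-1>0$.

Suppose that there are two heavy members. If $\eps_i\leq0$, then $\chi_i=0$
and so $Q_i'\geq0$. Let $\eps_i=1$. Every red cycle with $\eps_h=2$ has
$k_h=0$, so it is a non-heavy member of~$I$. Hence there is at most one such
cycle, Lemma~\ref{lem:goodmate} applies with $\gamma=0$, and
$Q_i'\geq-\chi_i$. By (H2) and (H4),
$$T\;\geq\;\frac{H(H-2)}2+\frac{3d^2}2-\chi\;\geq\;0 .$$

Both cases contradict $T\leq r-1$, and so no counterexample exists.
\qed\end{proof}

\section{Conclusions}\label{sec:conclu}

We have determined the crossing number of every toroidal grid. Together
with~\cite{OAI1,OAI2}, this gives exact formulas for all three families
mentioned in the introduction.

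Our argument relies on red cycles which are actually disjoint, and on the
fact that two intersecting red cycles contribute at least two crossings. It
therefore does not directly apply to variants which count crossing pairs of
edges, or only the pairs crossing an odd number of times. For complete and
complete bipartite graphs, Schaefer and \v Stefankovi\v c~\cite{SS} showed
that the formulas hold even for the independent odd crossing number. We do
not know whether the same is true for toroidal grids.

It would also be interesting to describe all optimal drawings of
$C_m\cart C_n$. A natural starting point is the extra term which a mate
contributes in Lemma~\ref{lem:weighted}, since we have used it only for heavy
cycles.

\end{document}
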